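\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}
\title[WED Approach to the Kirchhoff Equation]{Weighted Energy-Dissipation Approach to the Kirchhoff Equation in the Energy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kirchhoff equation has a global weak solution for every initial datum of finite energy, with no restriction on size or dimension. The energy of the solution exceeds the initial one by at most an arbitrarily small prescribed amount. The solution is unique if the datum is analytic, and there are infinitely many otherwise. The proof applies the noncausal regularization of the Weighted Energy-Dissipation approach to the scalar tension alone. The causal limit is a subsolution, which is then corrected by exciting high frequencies.
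\end{abstract}
\maketitle

\section{Introduction}
We consider the Cauchy problem for the abstract Kirchhoff equation
\begin{equation}\label{K}
\ddot u+m\big(\|A^{1/2}u\|^2\big)Au=0\quad\text{a.e. in }(0,\infty),\qquad u(0)=u_0,\quad \dot u(0)=u_1 .
\end{equation}
Here, $A$ is a nonnegative self-adjoint operator on a Hilbert space $H$, and the \emph{tension} $m$ is positive and increasing. The choice $A=-\Delta$, $m(s)=1+s$ gives Kirchhoff's model of the vibrating string \cite{Kir}, see Section \ref{sec:app}. Smooth solutions conserve the \emph{energy}
\[
E(t)=\|\dot u(t)\|^2+M\big(\|A^{1/2}u(t)\|^2\big),\qquad M(s)=\int_0^s m .
\]
This bound does not allow passing to the limit in $\|A^{1/2}u\|^2$, and existence for general data is a long-standing question \cite{Ber,Lio}. To our knowledge, it is open in the energy space $D(A^{1/2})\times H$ even for short times, and for long times it is open even for general $C^\infty$ data.

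We answer this question in the class of weak solutions. Our main result (Theorem \ref{main}) states that
\begin{enumerate}[(i)]
\item every datum of finite energy has a global weak solution with $E(t)\le E(0)+\delta\min\{t,1\}$, where $\delta>0$ is arbitrary,
\item the weak solution is unique if the datum is analytic,
\item there are infinitely many solutions as in (i) if it is not.
\end{enumerate}

The starting point is the \emph{Weighted Energy-Dissipation} (WED) approach, which Akagi, Stefanelli, and Voso \cite{ASV} extended to state-dependent dissipations. It replaces an evolution by the Euler--Lagrange problem of a functional on whole trajectories. For the scalar flow $y'=g$ the functional is
\[
y\mapsto\int_0^1e^{-\tau/\eps}\Big(\frac\eps2|y'|^2-gy\Big)\,\d\tau ,
\]
and the rate $\sigma=y'$ of the minimizer solves $-\eps\sigma'+\sigma=g$ with a condition at the final time. Thus $\sigma$ averages the \emph{future} values of $g$. We regularize only the argument of $m$ in this way. In a rescaled time $\tau$, we solve
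\begin{equation}\label{intro}
\ddot u+m(\sigma)Au=0,\qquad -\eps\sigma'-\ph\operatorname{Sign}(\sigma')+\sigma\ni\|A^{1/2}u\|^2+2\ph,
\end{equation}
with a final condition on $\sigma$. The function $\ph(\tau)$ is small and vanishes at $\tau=0$.

Giving up causality is what makes \eqref{intro} dissipative: a relaxation toward past values would feed energy into the system. The dissipation potential is the state-dependent function $m'(\sigma)(\eps|\sigma'|^2/2+\ph|\sigma'|)$. As in \cite{ASV}, the estimate follows by testing with the rate, using the final condition, and discarding an initial term by convexity. Since \eqref{intro} is a coupled system, we solve it by a fixed point rather than by one minimization, as is done for nonpotential problems in \cite{AM}. We then show that no energy escapes to infinite frequency in the \emph{causal limit} $\eps\to0$. The limit solves the linear equation exactly, and $\sigma$ exceeds $\|A^{1/2}u\|^2$ by a gap of order $\ph$.

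Closing this gap requires a different argument. A nonanalytic datum has high frequencies that a uniformly small oscillation of the tension can amplify. We use them to fill the gap. The amplification is the parametric resonance behind the counterexamples of Colombini, De Giorgi, and Spagnolo \cite{CDS}. The iteration from a strict subsolution follows the pattern of convex integration for the Euler equations \cite{DLS,Wie}. The quadratic invariant that controls all frequencies at once comes from the Lax pair of the modified Korteweg--de Vries equation \cite{AKNS}.

Let us review the earlier work on \eqref{K}. Global existence for analytic data goes back to Bernstein \cite{Ber} and was extended in \cite{Poh,AS,DS}. It also holds for quasi-analytic data \cite{Nis}, for small data in dispersive settings \cite{GH}, and for data with suitable spectral gaps \cite{Man,GG}. The problem is locally well posed in $D(A^{3/4})\times D(A^{1/4})$ \cite{AP}, and long lifespans for small periodic data are obtained in \cite{BH}. None of these results covers general large Sobolev data globally in time.

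As for the WED approach, see \cite{MS} for gradient flows. Its hyperbolic version was proposed by De Giorgi \cite{DG} and justified for semilinear waves in \cite{Ste,ST1}. Serra and Tilli \cite{ST2} showed that for quasilinear energies, including Kirchhoff's, the minimizers converge along subsequences to a trajectory of bounded energy. They did not identify it as a solution.

Our result has limits. The solutions are weakly continuous in the energy space, and we prove strong continuity only at $t=0$. We do not reach $\delta=0$ for nonanalytic data. We do not decide whether classical solutions can blow up, nor whether De Giorgi's minimizers converge to a solution.

Section \ref{sec:main} contains the setting and the main statement. We solve the regularized problem in Section \ref{sec:reg} and take the causal limit in Section \ref{sec:causal}. Section \ref{sec:pump} constructs the high-frequency corrections, and Section \ref{sec:gap} iterates them. Section \ref{sec:app} treats the PDE. The Appendices deal with analytic data and with a selection lemma.

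\section{Main result}\label{sec:main}

\subsection{Notation}
Let $H$ be a real separable Hilbert space with norm $\|\cdot\|$, let $A\ge0$ be self-adjoint on $H$, and set $X=D(A^{1/2})$. By the spectral theorem we may assume that $H=L^2(Y,\pi)$ and that $A^{1/2}$ is the multiplication by a function $k\ge0$. We call the points of $Y$ \emph{modes} and $k$ their \emph{frequency}. The datum $(u_0,u_1)\in X\times H$ is \emph{analytic} if
\begin{equation}\label{analytic}
\int_Ye^{\varrho k}\big(k^2u_0^2+u_1^2\big)\,\d\pi<\infty\quad\text{for some }\varrho>0 .
\end{equation}
We write $E_0$ for its energy. A \emph{weak solution} is a locally Lipschitz map $u:[0,\infty)\to H$ such that $(u,\dot u)$ is weakly continuous in $X\times H$, takes the initial values, and satisfies \eqref{K} in $X^*$.

A \emph{coefficient} is a measurable function $a$ on $[0,1]$ with values in a compact subset of $(0,\infty)$. Set $\d\tau=\sqrt a\,\d t$, $v=ku$, and $w=\dot u$. The linear equation $\ddot u+aAu=0$ becomes
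\begin{equation}\label{lin}
v'=a^{-1/2}kw,\qquad w'=-a^{1/2}kv,
\end{equation}
where the prime denotes $\d/\d\tau$. The \emph{state} of $a$ is the solution of \eqref{lin} starting from $(ku_0,u_1)$, computed mode by mode. We call $a$ \emph{regular} if $a\in C^\infty((0,1])$ and its state belongs to $H\times H$ for every $\tau$.

\subsection{Preliminaries}
The following facts are classical, and part (iii) is due to \cite{CDS}. They hold on any compact time interval.

\begin{lemma}[Linear estimates]\label{linear}
Let all coefficients take values in a fixed compact subset of $(0,\infty)$. Let $(v,w)$ solve \eqref{lin} for one frequency $k$, and set $h=v^2+w^2$.
\begin{enumerate}[\rm(i)]
\item $h(\tau)\le e^{ck|\tau-\tau_0|}h(\tau_0)$. If $a_n\to a$ in $L^1$, the corresponding solutions converge uniformly in $\tau$, and uniformly for bounded frequencies and data.
\item If $a\in BV(\tau_0,1)$, then $\d(w^2+av^2)=v^2\,\d a$ and $h\le c\,h(\tau_0)$ on $[\tau_0,1]$. Here $c$ depends on the variation of $a$ but not on $k$.
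\item For every $\eta>0$ there is $c=c(a,\eta)$ with $h(\tau)\le c\,e^{\eta k}h(\tau_0)$ for all $\tau,\tau_0,k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Gronwall's lemma. Since $(w^2)'+a(v^2)'=0$, every $\tilde a\in BV$ satisfies
\[
\d(w^2+\tilde av^2)=v^2\,\d\tilde a+(\tilde a-a)(v^2)'\,\d\tau .
\]
The choice $\tilde a=a$ gives the identity in (ii). The bound follows for smooth $a$ by Gronwall's lemma, and in general by mollification and (i). For (iii), take $\tilde a$ smooth and close to $a$ in $L^1$, and use $|(v^2)'|\le ckh$.
\end{proof}

Combining (i) and (ii) with dominated convergence, we obtain:
\begin{itemize}
\item[(C)] If $a_n\to a$ in $L^1$ with bounded variations on $[\tau_0,1]$, and the states converge in $H\times H$ at $\tau_0$, then they converge in $C([\tau_0,1];H\times H)$.
\end{itemize}

\subsection{Assumptions}
We require the following.
\begin{itemize}
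\item[\textbf{(A1)}] $m\in C^1([0,\infty))$, $m(0)>0$, and $m'>0$.
\item[\textbf{(A2)}] $(u_0,u_1)\in X\times H$.
\end{itemize}
No assumption is made on the spectrum of $A$.

\subsection{Main result}
\begin{theorem}[Global weak solutions]\label{main}
Assume {\rm(A1)--(A2)} and let $\delta>0$.
\begin{enumerate}[\rm(i)]
\item Problem \eqref{K} has a weak solution on $[0,\infty)$ such that
\begin{equation}\label{energy}
E(t)\le E_0+\delta\min\{t,1\}\qquad\text{for all }t\ge0 .
\end{equation}
Moreover, $(u(t),\dot u(t))\to(u_0,u_1)$ strongly in $X\times H$ as $t\to0$.
\item If the datum is analytic, the weak solution is unique and conserves the energy.
\item If the datum is not analytic, there are infinitely many solutions as in {\rm(i)}.
\end{enumerate}
\end{theorem}

Analytic data are covered by the known theory, which we recall in Appendix \ref{app:an}. Parts (i) and (iii) for the other data occupy Sections \ref{sec:reg}--\ref{sec:gap}.

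From now on we fix $E_*\ge E_0$, define $R$ by $M(R)=E_*+1$, and let
\[
\ph(\tau)=\delta_0\tau^\nu,\qquad \nu\ge1,\qquad 0<\delta_0<\min\{1,1/(3m(R))\} .
\]
The exponent $\nu$ is chosen in Section \ref{sec:gap}. In Sections \ref{sec:reg}, \ref{sec:causal}, and \ref{sec:gap}, the letter $c$ denotes varying constants that depend only on $m$ and $R$.

\section{Existence of solutions to the regularized problem}\label{sec:reg}

\subsection{The fixed point}
Let $\eps=1/n$ and multiply the datum by $\one_{\{k\le n\}}$. We temporarily replace $m$ by $m(\min\{\cdot,R\})$, and $M$ by the corresponding primitive. We seek $\sigma\in C^1([0,1])$ such that the state of $a=m(\sigma)$ satisfies
\begin{equation}\label{reg}
\eps\sigma'=\operatorname{sign}(\sigma-g)\,\big(|\sigma-g|-\ph\big)_+,\qquad \sigma(1)=g(1),\qquad g:=\|v\|^2+2\ph .
\end{equation}
This is the inclusion in \eqref{intro}.

By Lemma \ref{linear}(i), there is $L_n$ such that $0\le g\le L_n$ for every coefficient with values in $[m(0),m(R)]$. Given $\hat\sigma\in C([0,1];[0,L_n])$, compute $g$ from the coefficient $m(\hat\sigma)$ and solve \eqref{reg} backward in time. The solution stays between the extreme values of $g$, has Lipschitz constant at most $L_n/\eps$, and depends continuously on $\hat\sigma$. Schauder's theorem provides a fixed point.

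\subsection{A priori estimates}
Define
\[
F=\|w\|^2+M(\sigma)+a(g-\sigma).
\]
We have $(\|w\|^2)'+a(\|v\|^2)'=0$, so that $F'=2a\ph'+a'(g-\sigma)$. Testing \eqref{reg} with $a'$ yields
\begin{equation}\label{balance}
F'+\big(\ph+\eps|\sigma'|\big)|a'|=2a\ph' .
\end{equation}
The final condition gives $F(1)\ge0$. The convexity of $M$ and $\ph(0)=0$ give $F(0)\le\|w(0)\|^2+M(g(0))\le E_0$. Hence
\begin{equation}\label{apriori}
F\le E_0+2m(R)\ph,\qquad\int_0^1\big(\ph+\eps|\sigma'|\big)|a'|\le E_*+1 .
\end{equation}

At a maximum point of $\sigma$ we have $\sigma-g\le\ph$. Indeed, either the point is $\tau=1$, or $\sigma'\le0$ there. At this point $M(\sigma)\le F+a\ph<M(R)$. Thus $\sigma<R$ everywhere, and the truncation of $m$ is inactive. Finally, $\|w\|^2+ag=F+a\sigma-M(\sigma)$, so that
\begin{equation}\label{bounded}
\|v\|^2+\|w\|^2\le c\quad\text{on }[0,1].
\end{equation}

\section{The causal limit $\eps\to0$}\label{sec:causal}

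This section proves the following.

\begin{proposition}[Subsolution]\label{sub}
There is a regular coefficient $a=m(\sigma)$, with $0<\sigma\le R$, whose state satisfies
\[
\tfrac12\ph\le\sigma-\|v\|^2\le4\ph,\qquad\|w\|^2+M(\sigma)\le E_0+c\ph\qquad\text{on }(0,1].
\]
\end{proposition}

\subsection{Passage to the limit}
We mark the objects of Section \ref{sec:reg} by the index $n$. Since $m'$ is bounded below on $[0,R]$, estimate \eqref{apriori} shows that $\sigma_n$ is bounded in $BV(\tau_0,1)$ for every $\tau_0>0$, and that $\eps\sigma_n'\to0$ in $L^2$. By Helly's theorem and \eqref{balance}, along a subsequence $\sigma_n\to\sigma$ and $F_n\to F$ pointwise on $(0,1]$. For $a=m(\sigma)$ we obtain
\begin{equation}\label{limbal}
\d F+\ph|\d a|\le2a\ph'\,\d\tau\quad\text{on }(0,1),\qquad\int_{(0,1)}\ph\,|\d a|<\infty .
\end{equation}

The states converge mode by mode to the state $(v,w)$ of $a$, which satisfies \eqref{bounded} by Fatou's lemma. It is therefore weakly continuous on $[0,1]$. By Lemma \ref{linear}(ii) it is strongly continuous on $(0,1]$.

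Set $g=\|v\|^2+2\ph$. The pointwise convergence of $F_n$ allows us to define the energy lost at infinite frequency,
\[
e=\lim_n\big(\|w_n\|^2+a_n\|v_n\|^2\big)-\big(\|w\|^2+a\|v\|^2\big)\ge0 .
\]
With $M^*(a):=a\sigma-M(\sigma)$ we have $(M^*)'(a)=\sigma$ and
\begin{equation}\label{Fe}
F=e+\|w\|^2+ag-M^*(a).
\end{equation}

The loss is equally divided between kinetic and potential energy. Indeed,
\[
(v_nw_n/k)'=a_n^{-1/2}(w_n^2-a_nv_n^2).
\]
Hence the modes with $k>\Lambda$ contribute $O(1/\Lambda)$ to $a_n^{-1/2}(\|w_n\|^2-a_n\|v_n\|^2)$ in the sense of distributions, uniformly in $n$. The other modes converge strongly. It follows that $\|v_n\|^2\to\|v\|^2+\lambda$ weakly$^*$ in $L^\infty$, where $\lambda:=e/(2a)$. Since $|\sigma_n-g_n|\le\ph+\eps|\sigma_n'|$, we get
\begin{equation}\label{stab}
|\sigma-g-\lambda|\le\ph\quad\text{a.e.}
\end{equation}
In particular $\sigma\ge\|v\|^2$ and $a(g-\sigma)\ge-e/2-a\ph$. By \eqref{apriori} and \eqref{Fe},
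\begin{equation}\label{en1}
\tfrac12e+\|w\|^2+M(\sigma)\le E_0+3m(R)\ph\quad\text{a.e.}
\end{equation}
Weak continuity gives $\liminf_{\tau\to0}(\|w\|^2+M(\|v\|^2))\ge E_0$. Therefore $e$ has essential limit $0$ at $\tau=0$.

\subsection{No energy is lost}
We show that $e=0$. By \eqref{limbal}, \eqref{Fe}, and Lemma \ref{linear}(ii), the function $e$ is in $BV_{\rm loc}(0,1)$ and
\begin{equation}\label{de}
\d e\le\d M^*(a)-g\,\d a-\ph|\d a| .
\end{equation}
Since $g$ is continuous, \eqref{stab} holds for both one-sided limits at every point. We study $y=\sqrt a\,\lambda=e/(2\sqrt a)$ by means of the chain rule in $BV$ \cite[Thm.~3.96]{AFP}.

For the diffuse parts of the derivatives, \eqref{stab} and \eqref{de} give $\d e\le\lambda\,\d a$. This says that the diffuse part of $\d y$ is nonpositive.

At a jump, write $[f]=f_+-f_-$. We have $[M^*(a)]=(\sigma_-+\vartheta[\sigma])[a]$ for some $\vartheta\in[0,1]$. Then \eqref{stab} and \eqref{de} give $[e]\le(\lambda_-+\vartheta[\lambda])[a]$. As $[e]=2a_+[\lambda]+2\lambda_-[a]$ and $2a_+-\vartheta[a]\ge a_+$, we find
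\begin{equation}\label{jump}
[\lambda]\le-\frac{\lambda_-[a]}{2a_+-\vartheta[a]} .
\end{equation}
The first-order terms in $[a]$ cancel when we multiply $\lambda_+$ by $\sqrt{a_+}$, so that
\[
y_+\le y_-\big(1+c[a]^2\big).
\]

Suppose that $y_+>y_-$. Then $[\lambda]\ge-c\lambda_-|[a]|$, and \eqref{jump} gives $|[\lambda]|\le c\lambda_-|[a]|$. By \eqref{stab},
\[
|[\sigma]|\le2\ph+c\lambda_-|[\sigma]| .
\]
Near $\tau=0$ we have $c\lambda_-\le1/2$, and hence $|[a]|\le c\ph$.

We have proved that $\d y\le c\,y_-\ph|\d a|$ on some interval $(0,\tau_*)$. By \eqref{limbal} we may shrink $\tau_*$ so that $c\int_{(0,\tau_*)}\ph|\d a|\le1/2$. Since $y(0+)=0$, the essential supremum of $y$ on $(0,\tau_*)$ is at most half of itself. So $e=0$ a.e.\ there, and the states converge strongly at almost every $\tau<\tau_*$. By (C) they converge strongly at all later times. Thus $e=0$, and \eqref{stab} reads
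\begin{equation}\label{gap0}
\ph\le\sigma-\|v\|^2\le3\ph\quad\text{a.e.}
\end{equation}

\subsection{Smoothing}
Let $(\chi_j)$ be a smooth, locally finite partition of unity on $(0,1]$, with supports compact in $(0,1]$. For $j=1,2,\dots$ in turn, replace $\chi_ja$ by $\chi_ja^{(j)}$, where $a^{(j)}$ is a one-sided mollification of $a$.

The $j$-th replacement does not affect the state before the support of $\chi_j$. By (C), we can take the mollification so fine that it changes the state at each time $\tau$ by at most $2^{-j}\beta\ph(\tau)$ in $H\times H$, for a given $\beta>0$. By \eqref{gap0} and the continuity of $\|v\|^2$, we can also ensure that
\[
\tfrac34\ph\le m^{-1}(a^{(j)})-\|v\|^2\le\tfrac{13}4\ph\quad\text{on }\operatorname{supp}\chi_j .
\]
By Lemma \ref{linear}(i), the limit of these states is the state of $\sum_j\chi_ja^{(j)}$. For small $\beta$, this coefficient satisfies Proposition \ref{sub}, the energy bound coming from \eqref{en1}.

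\section{Excitation of high frequencies}\label{sec:pump}

For a locally Lipschitz coefficient, set $z=a^{1/4}v-ia^{-1/4}w$ and $q=a'/(4a)$. System \eqref{lin} becomes $z'=ikz+q\bar z$. The \emph{action} $N=|z|^2$ and the square $Z=z^2$ satisfy
\begin{equation}\label{NZ}
N'=2q\Re Z,\qquad Z'=2ikZ+2qN .
\end{equation}
We also write
\[
P_a=\sqrt a\,\|v\|^2=\|\Re z\|^2,\qquad K_a=\|w\|^2/\sqrt a=\|\Im z\|^2 .
\]
If $q$ is a fixed smooth function, then $(N-q\Im Z/k)'=-q'\Im Z/k$. Consequently,
\begin{equation}\label{free}
N(\tau)=\big(1+O(1/k)\big)N(\tau_0)\quad\text{as }k\to\infty .
\end{equation}
In this section, $o(1)$ refers to an index $j\to\infty$, which we often omit. Constants are independent of $j$ and of the mode.

\subsection{Pumps}
Let $J=[\tau_-,\tau_+]$, $q_0\in C^\infty(J)$, and $\rho\in C^\infty(J;(0,2))$. Let $\omega=\omega_j$ and $Q=Q_j$ satisfy $Q\to\infty$ and $Q/\omega\to0$. The \emph{pump} with carrier $\omega$, strength $Q$, and envelope $\rho$ is the solution of
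\begin{equation}\label{duff}
p''+4\omega^2p-2p^3=2\frac{\rho'}{\rho}p',\qquad p(\tau_-)=0,\quad p'(\tau_-)=\pm2\omega Q\rho(\tau_-).
\end{equation}
Without the cubic term, there would be further resonances near the multiples of $\omega$.

\begin{lemma}[Pumps]\label{pump}
For large $j$ the pump exists on $J$, $|p|\le Q(\rho+o(1))$, and $\int_{\tau_-}^\tau p\to0$ uniformly. For $q=q_0+p$ the following hold.
\begin{enumerate}[\rm(i)]
\item If $|k-\omega|\ge Q$, then $N\le cN(\tau_-)$ on $J$.
\item Let $\rho\equiv1$, and let $\mathbf N=\int_{Y'}N\,\d\pi$ for a set $Y'$ of modes with $|k-\omega|\le Q/8$. For one of the two signs in \eqref{duff},
\[
\mathbf N(\tau)\ge c^{-1}e^{Q(\tau-\tau_-)/3}\,\mathbf N(\tau_-)\quad\text{on }J .
\]
\item Let $\rho(\tau_-)\le1$, $N(\tau_-)=1$, and $(k_j-\omega)/Q\to d\ge1$. Set $\mathsf g=(1-\rho^2/(4d^2))^{-1/2}$. Then $N\le2\sqrt3\,\mathsf g+o(1)$ uniformly, $Z\to0$ weakly$^*$, and every weak$^*$ limit of $N$ is at least $\mathsf g/\sqrt3$.
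\end{enumerate}
If $\rho\equiv1$, the estimates are uniform over all subintervals of a fixed interval.
\end{lemma}

\begin{proof}
$\bullet$ \emph{Step 1: The pump.} Set $b=\rho'/\rho$, $\xi=(p'/(2\omega)+ip)/Q$, and $\mathcal H=|\xi|^2-p^4/(4\omega^2Q^2)$. Then $\mathcal H'=4b(\Re\xi)^2$. As long as $|p|\le\omega$ we have $|\xi|^2\le\frac43\mathcal H$, so $\xi$ is bounded and $|p|\le cQ<\omega$. Thus $p$ exists on $J$, and
\begin{equation}\label{xi}
\xi'=2i\omega\xi+O(Q^2/\omega+1)=2i\omega\xi+o(Q).
\end{equation}
We shall use repeatedly the following fact. If $f$ is bounded and $f'=i\ell\omega f+o(\omega)$ with $\ell\ne0$ fixed, then $f\to0$ weakly$^*$. This applies to $\xi^2$. Every uniform limit of $\mathcal H$ hence solves $\mathcal H'=2b\mathcal H$, and $|\xi|\to\rho$ uniformly.

The function $\Theta=2\omega^2-p^2+p'=2\omega^2(1+o(1))$ satisfies $\Theta'=-2p\Theta+2bp'$. Dividing by $\Theta$ and integrating gives $\int p\to0$.

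$\bullet$ \emph{Step 2: Proof of {\rm(i)}.} Let $\alpha=k^2-\omega^2+p^2/2$ and
\[
I=\alpha N-\tfrac12p'\Re Z-kp\Im Z .
\]
By \eqref{NZ} and \eqref{duff},
\begin{equation}\label{I}
I'=-bp'\Re Z+q_0\big(2\alpha\Re Z-p'N\big).
\end{equation}
The last two terms of $I$ are together bounded by $\max\{k,\omega\}Q|\xi|N$. If $|k-\omega|\ge Q$, then $|k^2-\omega^2|\ge\omega Q$ and
\[
\frac{\max\{k,\omega\}\,Q}{|k^2-\omega^2|}=\frac{Q}{2|k-\omega|}+\frac{Q}{2(k+\omega)}\le\frac12+o(1).
\]
Since $\max\rho<2$, the quantity $|I|$ is comparable to $|k^2-\omega^2|N$. By \eqref{I} we get $|I'|\le c|I|$, and (i) follows.

$\bullet$ \emph{Step 3: Proof of {\rm(ii)}.} Let $\zeta=Z\bar\xi+\frac{Q}{4\omega}\bar\xi^2N$. We have $2p\bar\xi=-iQ|\xi|^2+iQ\bar\xi^2$ and $(\bar\xi^2N)'=-4i\omega\bar\xi^2N+O(Q)N$. Together with \eqref{NZ} and \eqref{xi}, this gives
\begin{equation}\label{zeta}
\zeta'=2i(k-\omega)Z\bar\xi-iQ|\xi|^2N+o(Q)N .
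\end{equation}
Under the assumptions of (ii), the function $\mathbf S=-\int_{Y'}\Im\zeta\,\d\pi$ therefore satisfies $\mathbf S'\ge Q\mathbf N/2$ and $|\mathbf S|\le3\mathbf N/2$.

Changing the sign of the pump changes the sign of $\xi$. We can thus arrange that $\mathbf S(\tau_-)\ge-o(1)\mathbf N(\tau_-)$. As $\mathbf N'\ge-3Q\mathbf N$, we obtain $\mathbf S(\tau_-+1/Q)\ge\mathbf N(\tau_-)/7$. From then on $\mathbf S'\ge Q\mathbf S/3$, which proves (ii).

$\bullet$ \emph{Step 4: Proof of {\rm(iii)}.} By the argument of Step 2, $N$ is bounded. The functions $Z$, $Z\xi$, and $N\xi$ tend to $0$ weakly$^*$, by the fact stated in Step 1. Let $N\to N_*$ weakly$^*$ along a subsequence. Dividing \eqref{zeta} by $Q$ shows that $Z\bar\xi\to\rho^2N_*/(2d)$ weakly$^*$.

Moreover,
\[
I/(\omega Q)=2dN-\Re(Z\bar\xi)+o(1).
\]
By \eqref{I} this function is uniformly Lipschitz, and we may assume that it converges uniformly to some $I_*$. We use $2\Re\xi\Re Z=\Re(Z\bar\xi)+\Re(Z\xi)$ to pass to the limit in \eqref{I}, where the terms with $q_0$ disappear. The result is
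\[
I_*=\frac{4d^2-\rho^2}{2d}N_*,\qquad I_*'=-\frac{\rho\rho'}{2d}N_* .
\]
Hence $I_*=\kappa\sqrt{4d^2-\rho^2}$ and $N_*=\kappa\mathsf g$ for a constant $\kappa$. From $|I_*(\tau_-)-2d|\le\rho(\tau_-)\le1\le d$ we get $1/\sqrt3\le\kappa\le\sqrt3$. Finally, $(2d-\rho)N\le I_*+o(1)$ yields $N\le2\kappa\mathsf g+o(1)$.
\end{proof}

\subsection{One layer}
For the rest of this section, the datum is not analytic and $a$ is regular. We fix $\tau_1\in(0,1)$, $\eta>0$, $G\ge1$, an open set $O$, and a compact set $S\subset O$ such that
\begin{equation}\label{window}
\overline O\subset(\tau_1,1),\qquad G^2|O|\le\tau_1/4000 .
\end{equation}
We add an action of order $G\eta$ on $O$, at the price of an action of order $\eta$ on all of $[\tau_1,1]$.

\begin{lemma}[Layer]\label{layer}
There are regular coefficients $a_j\to a$ uniformly, with $a_j=a$ on $(0,\tau_1/2]$, such that $\Delta P=P_{a_j}-P_a$ and $\Delta K=K_{a_j}-K_a$ satisfy
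\begin{gather*}
-o(1)\le\Delta P,\,\Delta K\le4\eta\one_{[\tau_1,1]}+5G\eta\one_O+o(1)\quad\text{uniformly},\\
\Delta K-\Delta P\to0\ \text{weakly}^*,\qquad\liminf_j\int_Sf\,\Delta P\ge\frac{G\eta}6\int_Sf\quad\text{for all bounded }f\ge0 .
\end{gather*}
\end{lemma}

\begin{proof}
Choose $\tau_0$ with $\tau_1<2\tau_0<1$ and $\overline O\subset(2\tau_0,1)$. Let $\mu$ be the image of the measure $N(\tau_0)\pi$ under $k$. By Lemma \ref{linear}(iii), $\int e^{\varrho k}\d\mu=\infty$ for every $\varrho>0$. We apply Lemma \ref{select} with $L=(64+256G^2)/\tau_0$ and obtain $\omega=\omega_j$ and $\gamma=\gamma_j$ such that $\gamma\to\infty$, $\gamma/\omega\to0$, and
\begin{equation}\label{seed}
\mu\big(\{|k-\omega|\le\gamma\}\big)\ge e^{-\gamma},\qquad\mu\big(\{|k-\omega|\le L\gamma\}\big)\le ce^{-\gamma/2}.
\end{equation}
Define
\begin{gather*}
Q_1=8\gamma/\tau_0,\qquad Q_2=8Q_1,\qquad Q_3=2G^2Q_2,\qquad\tilde\omega=\omega-Q_2-Q_3,\\
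Y_1=\{|k-\omega|\le Q_1\},\qquad Y_2=\{|k-\omega|\le Q_2\},\qquad Y_3=\{|k-\tilde\omega|<Q_3\}.
\end{gather*}
The sets $Y_2\supset Y_1$ and $Y_3$ are disjoint and contained in $\{|k-\omega|\le L\gamma\}$.

Let $q_0=a'/(4a)$. We take $a_j=a\exp(4\int_0^\tau p)$, where $p$ consists of three consecutive pumps and vanishes elsewhere. By Lemma \ref{pump}, $a_j\to a$ uniformly.

$\bullet$ \emph{Step 1: Preparation.} The first pump starts at $\tau_0$ with carrier $\omega$, strength $Q_1$, and envelope $1$. Its sign is given by Lemma \ref{pump}(ii) for the modes with $|k-\omega|\le\gamma$. We stop it when the total action of $Y_1$ first reaches $1/\gamma$. By \eqref{seed} this happens before $3\tau_0/2$, because $Q_1\tau_0/6-\gamma=\gamma/3$.

$\bullet$ \emph{Step 2: Activation.} The second pump starts at $2\tau_0-\gamma^{-1/2}>\tau_1$ with carrier $\omega$, strength $Q_2$, and envelope $1$. Up to this time the action of $Y_2$ is $o(1)$, by Lemma \ref{pump}(i), \eqref{free}, and \eqref{seed}. At this time the action of $Y_1$ is at least $1/(2\gamma)$.

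We choose the sign by Lemma \ref{pump}(ii) for $Y_1$, and stop when the action of $Y_2$ first reaches $\eta$. This happens before $2\tau_0$, since $Q_2\gamma^{-1/2}\gg\log\gamma$. By \eqref{free}, the action of $Y_2$ stays equal to $\eta+o(1)$ from then until $2\tau_0$.

$\bullet$ \emph{Step 3: Modulation.} The third pump runs on $[2\tau_0,1]$ with carrier $\tilde\omega$ and strength $Q_3$. By \eqref{window} we can choose its envelope so that
\[
0<\rho\le2-G^{-2},\qquad\rho=2-G^{-2}\text{ on }S,\qquad\rho\le1\text{ off }O,\qquad\int\rho\le\frac{3\tau_0}{2000\,G^2}.
\]
On $Y_2$ we have $(k-\tilde\omega)/Q_3\in[1,1+G^{-2}]$. For $d$ in this interval,
\[
\mathsf g\le\sqrt2\,G\ \text{ everywhere},\qquad\mathsf g\le2/\sqrt3\ \text{ off }O,\qquad\mathsf g\ge G/\sqrt3\ \text{ on }S .
\]
Lemma \ref{pump}(iii) applies to every sequence of modes of $Y_2$, up to subsequences. Its conclusions therefore hold uniformly on $Y_2$, relative to $N(2\tau_0)$. Hence
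\[
\int_{Y_2}N\,\d\pi\le4\eta+5G\eta\one_O+o(1),\qquad\int_{Y_2}Z\,\d\pi\to0\ \text{weakly}^*,
\]
and the weak$^*$ limits of $\int_{Y_2}N\,\d\pi$ are at least $G\eta/3$ on $S$. Recall that $2(\Re z)^2=N+\Re Z$ and $2(\Im z)^2=N-\Re Z$. So the contributions of $Y_2$ to $P_{a_j}$ and $K_{a_j}$ have the properties claimed for $\Delta P$ and $\Delta K$.

$\bullet$ \emph{Step 4: The other modes.} By Lemma \ref{pump}(i), the first two pumps amplify the modes of $Y_3$ by a bounded factor. By \eqref{NZ}, the third amplifies their action by at most $c\exp(2\int|p|)$, and
\[
2\int|p|\le2Q_3\Big(\int\rho+o(1)\Big)\le0.4\,\gamma .
\]
In view of \eqref{seed}, the action of $Y_3$ is $o(1)$ uniformly.

Outside $Y_2\cup Y_3$ we have $N\le cN(\tau_0)$ on $[\tau_0,1]$, again by Lemma \ref{pump}(i). Each fixed mode eventually lies outside $Y_2\cup Y_3$, and it converges uniformly to its unperturbed value by Lemma \ref{linear}(i). By dominated convergence, these modes contribute $P_a+o(1)$ and $K_a+o(1)$, uniformly in time.

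It remains to make $a_j$ smooth. For fixed $j$, we approximate $p$ in $L^1$ by a smooth function vanishing on $(0,\tau_1/2]$. By (C), this changes the state as little as we wish.
\end{proof}

\subsection{Control of the kinetic energy}
At times when a layer adds little potential energy, it may add much kinetic energy. We prevent these errors from accumulating by splitting the layer into many small ones.

\begin{proposition}[Correction]\label{corr}
Let $f\ge0$ be bounded and $\beta>0$. There is a regular coefficient $\tilde a$, with $|\tilde a-a|\le\beta$ and $\tilde a=a$ on $(0,\tau_1/2]$, such that $\Delta P=P_{\tilde a}-P_a$ and $\Delta K=K_{\tilde a}-K_a$ satisfy
\begin{gather}
-\beta\le\Delta P\le4\eta\one_{[\tau_1,1]}+5G\eta\one_O+\beta,\label{c1}\\
\Delta K-\Delta P\le4\eta\one_{[\tau_1,1]}+\beta,\label{c2}\\
\int_Sf\,\Delta P\ge\frac{G\eta}6\int_Sf-\beta .\label{c3}
\end{gather}
\end{proposition}

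\begin{proof}
We apply Lemma \ref{layer} $n$ times in succession, with $\eta/n$ in place of $\eta$. Let $W_l$ be the total change of $K-P$ after $l$ layers, which is a continuous function. For the next layer we use the sets
\[
O_l=O\cap\{W_l<\beta/2\},\qquad S_l=S\cap\{W_l\le\beta/4\}.
\]
For fixed $n$, the errors denoted by $o(1)$ below can be made arbitrarily small by taking $j$ large in each layer.

Summing the pointwise bounds gives \eqref{c1}. The term with $G$ acts only where $W_l<\beta/2$, so by induction
\[
W_l\le\frac\beta2+\frac{5G\eta}n+\frac{4\eta l}n\one_{[\tau_1,1]}+o(1).
\]
This gives \eqref{c2} for large $n$.

Each increment of $W_l$ is bounded by $9G\eta/n+o(1)$ and tends weakly to $0$ as $j\to\infty$. It is hence almost orthogonal in $L^2$ to the sum of the previous ones, and $\|W_l\|_{L^2}^2\le81G^2\eta^2/n+o(1)$. By Chebyshev's inequality, $|S\setminus S_l|\to0$ as $n\to\infty$, uniformly in $l$. Since
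\[
\int_Sf\,\Delta P\ge\sum_{l<n}\frac{G\eta}{6n}\int_{S_l}f-o(1),
\]
inequality \eqref{c3} follows for large $n$.
\end{proof}

\section{Closing the gap}\label{sec:gap}

Let the datum be nonanalytic. For a regular coefficient $a=m(\sigma)$ we define the \emph{gap}
\[
D_a=\sqrt a\,\big(\sigma-\|v\|^2\big)=\sqrt a\,m^{-1}(a)-P_a .
\]
Our aim is to drive it to zero.

\subsection{The iteration}
Set
\[
\theta=\Big(1-\frac1{480}\Big)^{1/4},\qquad\Gamma=50\sqrt{m(R)/m(0)},\qquad G=\frac\Gamma{1-\theta}.
\]
Choose $\nu\ge1$ so large that $r=4^{-1/\nu}$ satisfies
\begin{equation}\label{r}
16\,G^2(1-r)\le r/4000 .
\end{equation}
For integers $i,n\ge0$ define
\[
I_i=[r^{i+1},r^i],\qquad f_{n,i}=\tfrac1{10}\sqrt{m(0)}\,\delta_0\,4^{-i}\,\theta^{(n-i)_+}.
\]
We construct regular coefficients $a_n=m(\sigma_n)$ whose gaps $D_n$ satisfy, for every $i$,
\begin{equation}\label{inv}
D_n>f_{n,i}\ \text{ on }I_i,\qquad\frac1{|I_i|}\int_{I_i}D_n^4<(\Gamma f_{n,i})^4 .
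\end{equation}
Since $\delta_04^{-i-1}\le\ph\le\delta_04^{-i}$ on $I_i$, the coefficient $a_0$ of Proposition \ref{sub} satisfies \eqref{inv} for $n=0$.

Let $a_n$ be given. Fix $i\le n$ and set $\Lambda=\Gamma f_{n,i}$. The sets
\[
T_l=I_i\cap\{2^{l-1}\Lambda<D_n\le2^l\Lambda\},\qquad l\ge0,
\]
are empty for large $l$. Choose compact sets $S_l\subset T_l$ in the interior of $I_i$ with $\int_{S_l}D_n^4\ge\frac12\int_{T_l}D_n^4$. Choose pairwise disjoint open sets $O_l\supset S_l$, compactly contained in the interior of $I_i$, on which $D_n>2^{l-1}\Lambda$. Let $\tau_1$ be an interior point of $I_i$ strictly to the left of their closures, and put
\[
G_l=4^lG,\qquad\eta_l=\frac{2^{-l}\Lambda}{20\,G}.
\]
By \eqref{inv}, $|O_l|\le16^{1-l}|I_i|$. Hence \eqref{r} shows that $G_l$ and $O_l$ satisfy \eqref{window}.

We apply Proposition \ref{corr} with these data and $f=D_n^3$, successively for all of the finitely many pairs $(i,l)$ with $i\le n$ and $S_l\neq\emptyset$. The result is $a_{n+1}$. The tolerances $\beta$ are at our disposal, and $o(1)$ now denotes errors that vanish with them. Nothing changes on $(0,r^{n+1}/2]$.

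$\bullet$ \emph{The lower bound.} The layers of one interval satisfy $\sum_l4\eta_l\le2\Lambda/(5G)$. On $I_i$, only the layers of the intervals $I_{i'}$ with $i\le i'\le n$ contribute more than $o(1)$. We have $f_{n,i'+1}\le f_{n,i'}/2$, so their terms $4\eta_l$ add up to at most
\begin{equation}\label{resid}
\frac{4\Gamma f_{n,i}}{5G}=\frac45(1-\theta)f_{n,i}.
\end{equation}
On $O_l$ we also have $D_n-5G_l\eta_l>2^{l-2}\Lambda>f_{n,i}$. By \eqref{c1} we conclude that $D_{n+1}>\theta f_{n,i}=f_{n+1,i}$ on $I_i$.

$\bullet$ \emph{The upper bound.} As $0<D_{n+1}\le D_n+o(1)$, we have $D_{n+1}^4\le D_n^3D_{n+1}+o(1)$ on $I_i$. On $S_l$ we have $G_l\eta_l/6=2^l\Lambda/120\ge D_n/120$. Thus \eqref{c1} and \eqref{c3} yield
\[
\int_{I_i}D_{n+1}^4\le\int_{I_i}D_n^4-\frac1{240}\int_{I_i\cap\{D_n>\Lambda/2\}}D_n^4+o(1)
\le\Big(1-\frac1{240}\cdot\frac{15}{16}\Big)\Lambda^4|I_i|+o(1).
\]
For small tolerances, the right-hand side is less than $\theta^4\Lambda^4|I_i|$.

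For $i>n$ we have $f_{n+1,i}=f_{n,i}$. The gap changes on finitely many of these intervals, and only by $o(1)$. The strict inequalities \eqref{inv} therefore persist there, and the induction step is complete.

\subsection{Passage to the limit}
Let $(v_n,w_n)$ be the state of $a_n$. We impose three further conditions on the tolerances.

First, we ask that $|\sigma_{n+1}-\sigma_n|\le2^{-n-3}\ph$. Then $\sigma_n$ converges uniformly to some $\sigma$, and $|\sigma_n-\sigma_0|\le\ph/4$. In particular, all $\sigma_n$ take values in $(0,R+1]$.

Second, we use \eqref{c2} and \eqref{resid}. They allow us to require that step $n$ increases $K-P$ on $I_i$ by at most $(1-\theta)f_{n,i}$ if $i\le n$, and by at most $2^{-n}f_{0,i}$ if $i>n$. The total increase on $I_i$ is then at most $3f_{0,i}\le c\ph$. Moreover, $P_{a_n}<\sqrt{a_n}\,\sigma_n\le P_{a_0}+c\ph$. It follows that $K_{a_n}\le K_{a_0}+c\ph$, and Proposition \ref{sub} gives
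\begin{equation}\label{en2}
\|v_n\|^2<\sigma_n,\qquad\|w_n\|^2+M(\sigma_n)\le E_0+c\ph\qquad\text{on }(0,1].
\end{equation}

Third, for $n\ge1$ there is $\beta_n>0$ such that the state of every coefficient $\tilde a$ with $|\tilde a-a_n|\le\beta_n$ satisfies
\[
\int_0^1\|\tilde v\|^2\ge\int_0^1\|v_n\|^2-\frac1n .
\]
This follows by discarding the high frequencies of $v_n$ and applying Lemma \ref{linear}(i). We ask that all changes of the coefficient after $a_n$ add up to at most $\beta_n$.

Let $(v,w)$ be the state of $a=m(\sigma)$. By \eqref{en2} and Fatou's lemma,
\begin{equation}\label{en3}
\|v\|^2\le\sigma,\qquad\|w\|^2+M(\|v\|^2)\le E_0+c\ph\qquad\text{on }(0,1].
\end{equation}
On the other hand, the third condition and \eqref{inv} give
\[
\int_0^1\big(\sigma-\|v\|^2\big)\le c\limsup_n\int_0^1D_n\le c\limsup_n\sum_i|I_i|f_{n,i}=0 .
\]
Therefore $a=m(\|v\|^2)$ almost everywhere.

\subsection{Conclusion of the proof}
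Return to the time $t=\int_0^\tau a^{-1/2}$ and set $u(t)=u_0+\int_0^tw$. Then $ku=v$ and $\ddot u+ak^2u=0$ mode by mode. By \eqref{en3}, $u$ is a weak solution of \eqref{K} on an interval of length at least $m(R+1)^{-1/2}$, and $E(t)\le E_0+c\delta_0\min\{t,1\}$ there.

We may assume $\delta\le1$ and take $E_*=E_0+1$. At the end of the interval, $(u,\dot u)$ belongs to $X\times H$, and we restart from it. If this new datum is analytic we use Appendix \ref{app:an}, and otherwise we repeat the construction. We choose the successive values of $\delta_0$ with a small enough sum. The energy then stays below $E_*$, so the same $R$ serves on all intervals, and their lengths are bounded below. This gives a global weak solution satisfying \eqref{energy}.

Both terms of $E$ are weakly lower semicontinuous. By \eqref{energy}, each converges to its initial value as $t\to0$. Weak convergence and convergence of the norms give strong continuity at $t=0$, and Theorem \ref{main}(i) is proved.

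To prove (iii), add to $a_0$ a small multiple of a fixed bump function supported in the interior of $I_0$. By (C), this preserves \eqref{inv}. It also preserves the bounds of Proposition \ref{sub}, with $\ph/3$ and $5\ph$ in place of $\ph/2$ and $4\ph$, and these suffice for the iteration. The final coefficient can be made as close to the starting one as we wish. We thus obtain infinitely many different final coefficients. They correspond to different solutions, because $u$ determines $m(\|A^{1/2}u\|^2)$, and hence $\tau$ and $a$. \qed

\section{Application}\label{sec:app}

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be open and connected, not necessarily bounded, and consider
\begin{equation}\label{PDE}
u_{tt}-\Big(1+\int_\Omega|\nabla u|^2\,\d x\Big)\Delta u=0\ \text{ in }(0,\infty)\times\Omega,\qquad u=0\ \text{ on }(0,\infty)\times\partial\Omega .
\end{equation}

\begin{theorem}
Let $(u_0,u_1)\in H^1_0(\Omega)\times L^2(\Omega)$ and $\delta>0$.
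\begin{enumerate}[\rm(i)]
\item Problem \eqref{PDE} has a global weak solution with these initial values that satisfies \eqref{energy}.
\item Every energy-conserving solution on a bounded interval $[0,T)$, in particular the maximal strong solution, extends to a global weak solution with $E\le E_0+\delta$.
\item If the datum is nonzero and vanishes on a nonempty open set, there are infinitely many solutions as in {\rm(i)}. This includes all nonzero data in $C^\infty_c(\Omega)\times C_c^\infty(\Omega)$ that vanish on such a set.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the Dirichlet Laplacian on $L^2(\Omega)$, with $m(s)=1+s$. This gives (i).

In (ii), the pair $(u,u_t)$ is bounded in $X\times H$ and Lipschitz in $H\times X^*$. It has a weak limit at $T$ with energy at most $E_0$, from which we restart.

For (iii), suppose that the datum is analytic. For $l=0,1$ and small $y_0>0$, the function $\cosh(yA^{1/2})u_l$ is then harmonic in $\Omega\times(-y_0,y_0)$. Hence $u_0$ and $u_1$ are real analytic in $\Omega$ and vanish identically, a contradiction.
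\end{proof}

The solutions in (iii) do not contradict the local uniqueness of strong solutions \cite{AP}, which concerns a smaller class.

\appendix
\section{Analytic data}\label{app:an}

We recall the proof of Theorem \ref{main}(ii) and of existence for analytic data, see \cite{AS,DS}. Assume \eqref{analytic}.

For data truncated to $\{k\le n\}$, equation \eqref{K} is an ordinary differential equation. Its solutions $u_n$ are global and conserve the energy, so the tensions stay in a fixed compact subset of $(0,\infty)$. By Lemma \ref{linear}(i), the integral in \eqref{analytic} with exponent $\varrho/2$ stays bounded along $u_n$, uniformly in $n$, for a time depending only on $\varrho$, $m$, and $E_0$. On this interval $\|A^{1/2}u_n\|^2$ is uniformly Lipschitz and the high frequencies are uniformly small. A subsequence therefore converges to a solution that conserves the energy.

Apply Lemma \ref{linear}(iii) on the whole interval constructed so far. It shows that the final state satisfies \eqref{analytic} with every exponent less than $\varrho$. The construction can thus be repeated with a fixed time step, and the solution is global.

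Let now $u$ and $\tilde u$ be two weak solutions. Their tensions $a$ and $\tilde a$ are bounded on bounded intervals. By Lemma \ref{linear}(iii), both solutions are locally bounded in $D(A)\times X$, and $a$ is locally Lipschitz. The difference $y=u-\tilde u$ satisfies
\[
\ddot y+aAy=(\tilde a-a)A\tilde u,\qquad|\tilde a-a|\le c\|A^{1/2}y\| .
\]
Gronwall's lemma for $\|\dot y\|^2+a\|A^{1/2}y\|^2$ gives $y=0$.

\section{Selection of frequencies}

\begin{lemma}\label{select}
Let $\mu$ be a finite measure on $[0,\infty)$ with $\int e^{\varrho k}\d\mu=\infty$ for all $\varrho>0$, and let $L\ge1$. There are sequences with $\gamma_j\to\infty$ and $\gamma_j/\omega_j\to0$ such that
\[
\mu([\omega_j-\gamma_j,\omega_j+\gamma_j])\ge e^{-\gamma_j},\qquad\mu([\omega_j-L\gamma_j,\omega_j+L\gamma_j])\le(2L+1)e^{-\gamma_j/2}.
\]
\end{lemma}

\begin{proof}
Let $\gamma(\omega)$ be the least $\gamma\ge0$ with $\mu([\omega-\gamma,\omega+\gamma])\ge e^{-\gamma}$. Since $\mu$ is finite, $\gamma(\omega)\to\infty$ as $\omega\to\infty$. Moreover, $\liminf\gamma(\omega)/\omega=0$. Otherwise $\mu([\omega,\omega+1])\le e^{-\varrho\omega}$ for some $\varrho>0$ and all large $\omega$, contrary to the assumption.

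Start from a large $\omega^0$ with $\gamma(\omega^0)/\omega^0$ small. Whenever there is $\omega'$ with $|\omega'-\omega|\le L\gamma(\omega)$ and $\gamma(\omega')\le\gamma(\omega)/2$, move from the current point $\omega$ to $\omega'$. The total displacement is at most $2L\gamma(\omega^0)\le\omega^0/2$. The process stops, because $\gamma\ge1$ on $[\omega^0/2,\infty)$.

At the final point $\omega$, set $\gamma=\gamma(\omega)$, so that $\gamma/\omega\le2\gamma(\omega^0)/\omega^0$. Every closed interval of length $\gamma$ centered in $[\omega-L\gamma,\omega+L\gamma]$ has measure less than $e^{-\gamma/2}$. At most $2L+1$ such intervals are needed to cover this set. Letting $\omega^0\to\infty$ with $\gamma(\omega^0)/\omega^0\to0$ concludes the proof.
\end{proof}

\end{document}
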